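# Weakly Disordered Dirac Bands: Chern Number Rigidity and the Topological Anderson Insulator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak i.i.d. on-site disorder can turn a trivial two-dimensional band insulator into a localised phase with non-zero Chern number. Our theorem covers every two-band lattice Hamiltonian near a single Dirac point and confirms the phase boundary predicted by the self-consistent Born approximation. At disorder strength $\lambda$ we identify the Chern number with that of a renormalised periodic Hamiltonian, down to renormalised gaps of size $e^{-c/\lambda^2}$.

## 1. Introduction

The Hall conductance of a two-dimensional electron gas is an integer, the Chern number, whenever the Fermi energy lies among localised states [BES, AG]. In 2009 Li, Chu, Jain and Shen [LCJS] found numerically that disorder can also create a quantised conductance in a material that has none. They called the new phase the *topological Anderson insulator*. Groth, Wimmer, Akhmerov, Tworzydło and Beenakker [G+] explained it heuristically: in the self-consistent Born approximation, a scalar random potential can reverse the sign of the Dirac mass. Such a transition was later observed in photonic lattices [S+].

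Rigorous work in two dimensions has mostly concerned the survival of a Chern number that is already present without disorder. Germinet, Klein and Schenker [GKS] deduced dynamical delocalisation for random Landau Hamiltonians from this stability. Related results hold for superconductors [DDS] and twisted bilayer graphene [BOV]. Recently Panati, Rojas-Molina and Rossi [PRR] treated lattice Chern insulators, including regimes where disorder closes the spectral gap.

Much less is known about the creation of an index. For chiral chains in one dimension it can be read off from Lyapunov exponents [GS]. In two dimensions the closest result is due to Bal and Dang [BD], who used homogenisation to change the phase of a Dirac operator by a large, rapidly oscillating perturbation. To our knowledge the existence of the phase has remained open for the i.i.d. lattice model in which it was discovered.

There are two obstacles. First, the predicted gap has size $\lambda^2$ while the potential has size $\lambda$, so the spectrum covers the Fermi energy and only a mobility gap can remain. Second, the problem is critical. Perturbation theory on length scale $L$ is an expansion in $\lambda^2\log L$, and the mass has to be renormalised at every order. Diagrammatic methods have given localisation near the renormalised band edge in three dimensions [E], and Weyl points have been studied in a hierarchical approximation [AFP]. For the four-dimensional Anderson model, which is also critical, Green function fluctuations were analysed only recently, by elaborate expansions [GR, DS].

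We prove that the topological Anderson insulator exists in the lattice model of [LCJS, G+]. We show that the Born approximation locates the transition up to $O(\lambda^3)$, and we confine the transition to a window of width $O(e^{-c/\lambda^2})$.

The guiding idea comes from the *band rigidity* theorem of Alt, Erdős, Krüger and Schröder [AEKS, Section 5]. They deform a random matrix $A+W$ into a deterministic one along
$$\sqrt{1-t}\,W+A-t\,\mathcal S[M(\tau)],\qquad t\in[0,1],$$
where $M$ solves the Matrix Dyson Equation with self-energy operator $\mathcal S$. The drift replaces the self-energy lost with the noise, so a gap at $\tau$ stays open. Hence the number of eigenvalues below $\tau$ is the rank of $\mathbf 1_{(-\infty,0)}(M(\tau))$. We use such a compensated flow to transport a Chern number through a mobility gap.

The Dyson equation is only polynomially accurate in $\lambda$, so our drift must be built from the exact self-energy. This requires a local law on tori of side $e^{c/\lambda^2}$, which we prove without expansions. We introduce a scale-invariant norm $\|\cdot\|_*$ such that, for the resolvent $G$, the quantity $\|G\|_*^{-1}$ is an $O(\lambda)$-Lipschitz function of the potential. Its expectation satisfies a quadratic inequality, and a continuity argument keeps it of order one. The use of correctors and variance inequalities is borrowed from stochastic homogenisation [GO], where the averaged resolvent was studied in [B]. Concentration estimates were applied to weakly disordered Anderson models in [BDH].

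The results are stated in Section 2. Section 3 proves the local law, and Section 4 compares the self-energy with its Born approximation. Localisation along the flow and rigidity of the Chern number are established in Section 5. Section 6 treats the model of [LCJS, G+].

### Notations

We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$. Constants may depend on the *model parameters*, namely $h$, the single-site law, and the numbers $\kappa,\vartheta$ below. Unless indicated otherwise they do not depend on $\lambda$, $L$ or $\varepsilon$.

For vectors and $2\times2$ matrices $|\cdot|$ is the Euclidean norm. For lattice points it is the maximum norm, and for momenta it is the distance to $2\pi\mathbb Z^2$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{\rm hs}$ for the unnormalised Hilbert–Schmidt norm, and $\|\cdot\|_p$ for $\ell^p$ norms. The $2\times2$ blocks of an operator $K$ are $K_{xy}$. Translation invariant operators are identified with their symbols, and $\langle f\rangle=(2\pi)^{-2}\int_{[-\pi,\pi]^2}f(k)\,dk$. Finally, $\operatorname{Re}R=(R+R^*)/2$ and $\operatorname{Im}R=(R-R^*)/2i$.

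## 2. Main results

On $\ell^2(\mathbb Z^2;\mathbb C^2)$ we consider
$$H=h+A+\lambda V.\tag{2.1}$$
Here $h$ is translation invariant, $A$ is a Hermitian $2\times2$ matrix acting at every site, and $V$ is a random potential. The Fermi energy is absorbed into $A$.

**Assumption (A)** (Single Dirac point). The symbol $h(k)$ is a Hermitian matrix of trigonometric polynomials with $h(0)=0$ and $|h(k)^{-1}|\le C/|k|$ for $k\ne0$.

**Assumption (B)** (Disorder). We have $V_x=\sum_av_{x,a}\Pi_a$, where $\{\Pi_a\}$ consists either of the identity or of the two coordinate projections of $\mathbb C^2$. The $v_{x,a}$ are i.i.d. real variables with mean zero and variance one. Their law has a bounded, compactly supported density and satisfies a logarithmic Sobolev inequality.

**Remark 2.1.** Any centred density of variance one that is supported on an interval, and bounded above and below on it, is admissible. This includes the uniform law used in [LCJS, G+]. A Dirac point at another momentum, as in the Haldane model, can be moved to $k=0$ by a gauge transformation.

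The self-consistent Born approximation for (2.1) is the Dyson equation
$$M(k)^{-1}=h(k)+A-\lambda^2\mathcal S[\langle M\rangle],\qquad \mathcal S[R]:=\sum_a\Pi_aR\Pi_a.\tag{2.2}$$

**Definition 2.2** (Insulator). Fix $s:=1/16$. We call $H$ an *insulator* if there are $C,c>0$, depending on $H$, such that for all $\tau$ in a neighbourhood of $0$
$$\sup_{\eta\neq0}\mathbb E\big|(H-\tau-i\eta)^{-1}_{xy}\big|^s\le Ce^{-c|x-y|},\qquad x,y\in\mathbb Z^2.\tag{2.3}$$

This is the usual fractional moment form of Anderson localisation [AW]. It implies that $\mathbb E|P_{xy}|$ decays exponentially for $P=\mathbf 1_{(-\infty,0)}(H)$, see the proof of Lemma 5.2. Under such decay the *Chern number*
$$\operatorname{Ch}(H):=2\pi i\sum_{x,y}(x_1y_2-x_2y_1)\,\mathbb E\operatorname{Tr}P_{0x}P_{xy}P_{y0}\tag{2.4}$$
is an integer. For gapped translation invariant $H$ it is, up to orientation, the first Chern number of the bundle $\operatorname{Ran}P(k)$. We take these two facts from [BES, AG, PS].

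**Definition 2.3** (Gapping matrix). Let $0<\kappa\le1$. A Hermitian matrix $B$ with $0<|B|\le1/2$ is *$\kappa$-gapping* if
$$\operatorname{dist}\big(0,\operatorname{Spec}(h+\theta B)\big)\ge\kappa\theta|B|\qquad\text{for all }\theta\in[0,1].$$

Our technical input concerns the torus $\mathbb T=(\mathbb Z/L\mathbb Z)^2$. For momenta $k\in(2\pi/L)\mathbb T$ define the isometry $\mathbf e_k\colon\mathbb C^2\to\ell^2(\mathbb T;\mathbb C^2)$ by $(\mathbf e_k\xi)(x)=L^{-1}e^{ik\cdot x}\xi$. Assumptions (A) and (B) are in force from now on.

**Theorem 2.4** (Local law). *Fix $\kappa$. For all sufficiently small $\varepsilon>0$ and all large $L$ there is a continuous Hermitian matrix valued function $\Sigma_L$ on $[0,\varepsilon/\sqrt{\log L}]$, with $|\Sigma_L(\lambda)|\lesssim\lambda$, that has the following property. Let $B$ be $\kappa$-gapping with $|B|\ge1/L$, and let $H^{\mathbb T}=h+\Sigma_L(\lambda)+B+\lambda V$ act on $\ell^2(\mathbb T;\mathbb C^2)$. Then*
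$$\mathbb E\Big\|\Big((H^{\mathbb T}-z)^{-1}-(h+B-z)^{-1}\Big)\mathbf e_k\Big\|^2\lesssim\frac{\varepsilon}{(|k|+|B|)^2}\tag{2.5}$$
*for all $k$ and all $z=\tau+i\eta$ with $|\tau|\le\kappa|B|/2$ and $L^{-20}\le\eta\le L^{-1}$.*

**Corollary 2.5** (No eigenvalues in the renormalised gap). *In the setting of Theorem 2.4,*
$$\mathbb P\big(\operatorname{dist}(0,\operatorname{Spec}H^{\mathbb T})\le\kappa|B|/2\big)\lesssim L^{-16}.$$

The remaining results hold in infinite volume, at fixed disorder strength.

**Theorem 2.6** (Chern number rigidity). *For every $\kappa$ there are $c,\lambda_0>0$ and Hermitian matrices*
$$\Sigma_\lambda=\lambda^2\mathcal S[\langle h^{-1}\rangle]+O(\lambda^3),\qquad0<\lambda\le\lambda_0,\tag{2.6}$$
*such that the following holds. If $B$ is $\kappa$-gapping and $|B|\ge e^{-c/\lambda^2}$, then $H=h+\Sigma_\lambda+B+\lambda V$ is an insulator and*
$$\operatorname{Ch}(H)=\operatorname{Ch}(h+B).$$

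As a consequence we obtain a counterpart of the band mass formula of [AEKS].

**Corollary 2.7** (Chern number formula). *For every $\kappa$ there is $C$ such that the following holds for small $\lambda$. Suppose that (2.2) has a solution $M=(h+B_0)^{-1}$, where $B_0$ is $\kappa$-gapping and $C\lambda^3\le|B_0|\le1/4$. Then (2.1) is an insulator, and $\operatorname{Ch}(H)$ is the Chern number of the projection $\mathbf 1_{(-\infty,0)}(M)$.*

Our main application is the spin block of the HgTe quantum well studied in [LCJS, G+]. With Pauli matrices $\sigma_j$ and parameters $\alpha\ne0$, $\beta>|\gamma|$, it is
$$h(k)=\alpha(\sigma_1\sin k_1-\sigma_2\sin k_2)+w(k)(\beta\sigma_3+\gamma),\qquad w(k)=4-2\cos k_1-2\cos k_2.\tag{2.7}$$
We set
$$J:=\Big\langle\frac{w}{\alpha^2(\sin^2k_1+\sin^2k_2)+(\beta^2-\gamma^2)w^2}\Big\rangle\in(0,\infty).$$

**Theorem 2.8** (Topological Anderson insulator). *Let $H=h+m\sigma_3-E_F+\lambda V$ with $h$ from (2.7), and fix $\vartheta\in(|\gamma|/\beta,1)$. There are $c,C,m_0,\lambda_0>0$ and real numbers*
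$$m_\lambda=\beta J\lambda^2+O(\lambda^3),\qquad E_\lambda=\gamma J\lambda^2+O(\lambda^3)$$
*such that the following hold for $|m|\le m_0$ and $0<\lambda\le\lambda_0$.*

1. *If $|m-m_\lambda|\ge e^{-c/\lambda^2}$ and $|E_F-E_\lambda|\le\vartheta|m-m_\lambda|$, then $H$ is an insulator. Moreover $\operatorname{Ch}(H)=0$ for $m>m_\lambda$, and $|\operatorname{Ch}(H)|=1$ for $m<m_\lambda$.*
2. *Fix $m>0$ and $E_F=\gamma m/\beta$. Without disorder $H$ is gapped with Chern number zero. It is an insulator with $\operatorname{Ch}(H)=0$ if $\beta J\lambda^2\le m-C\lambda^3$, and an insulator with $|\operatorname{Ch}(H)|=1$ if $\beta J\lambda^2\ge m+C\lambda^3$.*
3. *For $E_F=E_\lambda$ there is $m_*$ with $|m_*-m_\lambda|\le e^{-c/\lambda^2}$ such that (2.3) does not hold with uniform constants for $m$ in any neighbourhood of $m_*$.*

**Remark 2.9.** For the uniform law the almost sure spectrum of $H$ contains $\operatorname{Spec}(h+A)+\lambda[-\sqrt3,\sqrt3]$. Thus there is no spectral gap in the disorder-induced phase $0<m<m_\lambda$. The scale $e^{-c/\lambda^2}$ is, up to the value of $c$, the size of $B$ at which the effective coupling $\lambda^2\langle|(h+B)^{-1}|^2\rangle$ becomes of order one. We do not prove that the critical point inside this window is unique, and we do not treat Fermi energies inside the renormalised bands.

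## 3. Proof of the local law

The proof has three parts. We first define a notion of stability for the resolvent. We then show that stability forces small fluctuations and an almost constant self-energy. Finally we show that these conclusions improve the stability bound, so that it propagates by continuity.

In this section all operators act on the torus. We study $G=(H-i\eta)^{-1}$, with $H$ as in (2.1), for parameters $p=(\lambda,A,\eta)$ in
$$\mathbb D:=\big\{0\le\lambda\le\varepsilon/\sqrt{\log L},\quad|A|\le2,\quad L^{-20}\le\eta\le L^{-1}\big\}.$$
The operator $\bar G:=\mathbb EG$ is translation invariant, so $\bar G\mathbf e_k=\mathbf e_k\widehat G(k)$ for a $2\times2$ matrix $\widehat G(k)$. We write $\mathring G:=G-\bar G$ and $\omega(k):=|k|+1/L$. The number $\varepsilon$ is always assumed small in terms of the model parameters.

### 3.1. Stability

For an operator $K$ let $\widetilde K_{xy}:=|K_{xy}|+|K_{yx}|$. For $u\in\mathbb T$ and $r\in\{0,\dots,L\}$ define
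$$\|K\|_{u,r}:=\Big(\sum_{y:|y-u|\le r}\ \sum_{x:|x-y|\ge r}\widetilde K_{xy}^4\Big)^{1/4},\qquad\|K\|_*:=\max_{u,r}\|K\|_{u,r}.$$
The first expression is a seminorm and the second is a norm. It is of order one for kernels decaying like $1/|x-y|$. The following deterministic lemma is proved in the appendix.

**Lemma 3.1.** *For every operator $K$ and every multiplication operator $W=(W_x)$,*
$$\|KWK\|_*\lesssim\Big(\sum_x|W_x|^2\Big)^{1/2}\|K\|_*^2,\qquad\big\|(\widetilde K_{xy}^2)_{x,y}\big\|\lesssim\|K\|_*^2\log L.\tag{3.1}$$

The logarithmic Sobolev inequality tensorises and implies Gaussian concentration and the Poincaré inequality [Le]. Thus, for $\ell$-Lipschitz $f$ and smooth $g$ depending on $(v_{x,a})$,
$$\mathbb Ee^{t(f-\mathbb Ef)}\le e^{Ct^2\ell^2}\quad(t\in\mathbb R),\qquad\mathbb E|g-\mathbb Eg|^q\lesssim\mathbb E|\nabla g|^q\quad(q=2,4).\tag{3.2}$$
The case $q=4$ follows from $q=2$, because for real centred $g$ the latter gives $\mathbb Eg^4\lesssim\mathbb E[g^2|\nabla g|^2]+(\mathbb E|\nabla g|^2)^2$.

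The derivative of $G$ with respect to $V$ in a direction $W$ is $-\lambda GWG$. By (3.1), the gradients of $\|G\|_{u,r}$ and $\|G\|_*$ are $O(\lambda\|G\|_*^2)$ for all real potentials. By the chain rule,
$$\|G\|_*^{-1}\quad\text{and}\quad X_{u,r}:=\|G\|_{u,r}/\|G\|_*^2\quad\text{are globally }O(\lambda)\text{-Lipschitz}.\tag{3.3}$$

Our control parameter is the continuous function
$$\Theta(p):=\mathbb E\|G\|_*^{-1}.$$
We call $p\in\mathbb D$ *stable* if $\Theta(p)\ge\sqrt\varepsilon$. In that case (3.2) and (3.3) give $\|G\|_*\le2/\sqrt\varepsilon$ outside an event of probability at most $e^{-c\varepsilon/\lambda^2}\le L^{-c/\varepsilon}$. By (3.1), the symmetric matrix $F:=(\widetilde G_{xy}^2)_{x,y}$ then satisfies
$$\lambda^2\|F\|\lesssim\varepsilon\qquad\text{with probability at least }1-L^{-c/\varepsilon}.\tag{3.4}$$

### 3.2. Probabilistic bound

For real $r\ge0$ set
$$T(r):=\sum_{|x|\ge r}\mathbb E|G_{x0}|^4,\qquad\bar T(r):=\sum_{|x|\ge r}|\bar G_{x0}|^4.$$

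**Lemma 3.2** (Fluctuations). *Let $p$ be stable. Then $\Gamma(k):=\widehat G(k)^{-1}$ exists for all $k$. The correctors*
$$\Phi_k:=G\mathbf e_k\Gamma(k)-\mathbf e_k,\qquad\Psi_k:=G^*\mathbf e_k\Gamma(k)^*-\mathbf e_k$$
*have mean zero, and*
$$\mathbb E\|\Phi_k\|^2+\mathbb E\|\Psi_k\|^2\lesssim\varepsilon,\tag{3.5}$$
$$T(r)\lesssim\bar T(r)+\varepsilon^2T(r/2)+L^{-2}.\tag{3.6}$$

*Proof.* Let $f$ be a deterministic vector. Since $\|G\|\le L^{20}$, the random quantities below are bounded by a fixed power of $L$, times $\|f\|_4^4$ where $f$ occurs. For small $\varepsilon$ the exceptional event in (3.4) therefore contributes at most $\varepsilon^2L^{-2}$, respectively $\varepsilon^2\|f\|_4^4$.

We have $|\nabla(Gf)(x)|^2\lesssim\lambda^2\sum_yF_{xy}|(Gf)(y)|^2$. We square this bound, sum over $x$, and use (3.2) and (3.4) to get
$$\mathbb E\|\mathring Gf\|_4^4\lesssim\lambda^4\,\mathbb E\big[\|F\|^2\|Gf\|_4^4\big]\lesssim\varepsilon^2\big(\mathbb E\|\mathring Gf\|_4^4+\|\bar Gf\|_4^4+\|f\|_4^4\big).$$
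The first term on the right is absorbed into the left side. Take $f=\mathbf e_k\xi$. Since $\|\cdot\|_2\le L^{1/2}\|\cdot\|_4$, with equality for plane waves,
$$\mathbb E\|\mathring G\mathbf e_k\xi\|_2^2\lesssim\varepsilon\big(|\widehat G(k)\xi|^2+|\xi|^2\big).\tag{3.7}$$
On the other hand, $\|H-i\eta\|\lesssim1$ implies
$$|\xi|^2\lesssim\mathbb E\|G\mathbf e_k\xi\|_2^2=|\widehat G(k)\xi|^2+\mathbb E\|\mathring G\mathbf e_k\xi\|_2^2.$$
Together with (3.7) this gives $|\xi|\lesssim|\widehat G(k)\xi|$, so $|\Gamma(k)|\lesssim1$. As $\Phi_k=\mathring G\mathbf e_k\Gamma(k)$, the bound on $\Phi_k$ follows from (3.7). The same argument applies to $G^*$.

For (3.6) we use $|\nabla G_{xy}|^2\lesssim\lambda^2(F^2)_{xy}$. Let $F^>_{xy}:=F_{xy}\mathbf 1(|x-y|\ge r/2)$. If $|x-y|\ge r$, then $(F^2)_{xy}\le(F^>F+FF^>)_{xy}$. By translation invariance and (3.2),
$$\sum_{|x|\ge r}\mathbb E|\mathring G_{x0}|^4\lesssim\frac{\lambda^4}{L^2}\,\mathbb E\big[\|F\|^2\|F^>\|_{\rm hs}^2\big]\lesssim\varepsilon^2T(r/2)+L^{-2}.\qquad\square$$

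For stable $p$ we define the exact *self-energy*
$$\Xi_p(k):=h(k)+A-i\eta-\Gamma(k).$$

**Proposition 3.3** (Regularity of the self-energy). *Let $p=(\lambda,A,\eta)$ and $p'=(\lambda,A',\eta')$ be stable. Then*
$$\Xi_p(k)=-\lambda\,\mathbb E\,\mathbf e_k^*V\Phi_k=O(\lambda),\qquad|\operatorname{Im}\Xi_p(k)|\lesssim\varepsilon\eta,\tag{3.8}$$
$$|\Xi_p(k)-\Xi_{p'}(k')|\lesssim\varepsilon\big(|k-k'|+|A-A'|+|\eta-\eta'|\big).\tag{3.9}$$

*Proof.* Applying $\mathbb E\,\mathbf e_k^*$ to $(H-i\eta)(\mathbf e_k+\Phi_k)=\mathbf e_k\Gamma(k)$ gives the first claim. The identity $\operatorname{Im}G=\eta G^*G$ yields $-\operatorname{Im}\Gamma(k)=\eta(1+\mathbb E\Phi_k^*\Phi_k)$. Hence $\operatorname{Im}\Xi_p(k)=\eta\,\mathbb E\Phi_k^*\Phi_k$, and the second claim follows from (3.5).

For (3.9), mark the objects belonging to $p'$ with primes, using the same potential. Let $U$ be multiplication by $e^{i(k'-k)\cdot x}$, so that $U\mathbf e_k=\mathbf e_{k'}$. The potential cancels in
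$$\Delta:=(H-i\eta)-U^*(H'-i\eta')U.$$
Thus $\Delta$ is deterministic and translation invariant, and $\|\Delta\|\lesssim|k-k'|+|A-A'|+|\eta-\eta'|$. We multiply the identity $G'U-UG=G'U\Delta G$ by $\Gamma'(k')\mathbf e_{k'}^*$ on the left and by $\mathbf e_k\Gamma(k)$ on the right. Taking expectations gives
$$\Gamma(k)-\Gamma'(k')=\mathbb E\,(\mathbf e_{k'}+\Psi'_{k'})^*U\Delta(\mathbf e_k+\Phi_k)=\mathbf e_k^*\Delta\mathbf e_k+\mathbb E\,(\Psi'_{k'})^*U\Delta\Phi_k.$$
The first term equals $(h(k)+A-i\eta)-(h(k')+A'-i\eta')$. The second is $O(\varepsilon\|\Delta\|)$ by (3.5). $\square$

### 3.3. Bootstrapping

**Proposition 3.4** (Self-improving bound). *Fix $C_0$ and let $\varepsilon$ be small depending on $C_0$. If $p$ is stable and $|\widehat G(k)|\le C_0/\omega(k)$ for all $k$, then*
$$T(r)\lesssim(1+r)^{-2},\qquad\Theta(p)\ge2\sqrt\varepsilon,\tag{3.10}$$
*with an implied constant depending on $C_0$. Moreover, the point $(0,0,1/L)$ is stable.*

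*Proof.* Constants in this proof may depend on $C_0$. By (3.9), $\Gamma$ is Lipschitz in $k$. Therefore
$$|\widehat G(k+q)-\widehat G(k)|\lesssim\frac{|q|}{\omega(k)\,\omega(k+q)}.$$
For a non-zero momentum $q$ we have $L^{-2}\sum_k\omega(k)^{-4/3}\omega(k+q)^{-4/3}\lesssim|q|^{-2/3}$. Indeed, by symmetry we may restrict to $|k+q|\ge|k|$, where $|k+q|\ge|q|/2$, and then split the sum at $|k|=|q|$. The Hausdorff–Young inequality now gives
$$\sum_x|e^{iq\cdot x}-1|^4|\bar G_{x0}|^4\lesssim\Big(L^{-2}\sum_k|\widehat G(k+q)-\widehat G(k)|^{4/3}\Big)^3\lesssim|q|^2.$$

Let $1\le r\le L/2$. Choose $q$ along the $j$-th axis with length $(2\pi/L)\max\{1,\lfloor L/4r\rfloor\}\lesssim1/r$. Then $|q\cdot x|\in[\pi/4,\pi]$ whenever $r\le|x_j|\le\min\{2r,L/2\}$. Hence $\sum_{r\le|x|<2r}|\bar G_{x0}|^4\lesssim r^{-2}$. Also $|\bar G_{00}|\lesssim L^{-2}\sum_k\omega(k)^{-1}\lesssim1$. Summing over dyadic scales yields
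$$\bar T(r)\lesssim(1+r)^{-2}.\tag{3.11}$$
By (3.6), the finite number $T_*:=\sup_{r\le L}(1+r)^2T(r)$ satisfies $T_*\lesssim1+\varepsilon^2T_*$. This proves the first bound in (3.10). By translation invariance it follows that $\mathbb E\|G\|_{u,r}^4\lesssim1$ for all $u,r$.

Now $\|G\|_*^{-1}=\max_{u,r}X_{u,r}$ is a maximum of $O(L^3)$ variables, each subgaussian on the scale $\lambda$ by (3.2) and (3.3). Consequently
$$\Theta\le\max_{u,r}\mathbb EX_{u,r}+C\lambda\sqrt{\log L},\qquad\mathbb EX_{u,r}\le\big(\mathbb E\|G\|_{u,r}^2\big)^{1/2}\big(\mathbb E\|G\|_*^{-4}\big)^{1/2}\lesssim(\Theta+\lambda)^2.$$
We arrive at the quadratic inequality
$$\Theta\lesssim\Theta^2+\varepsilon.$$
Stability means $\varepsilon\le\Theta^2$. Hence $\Theta\gtrsim1$, and so $\Theta\ge2\sqrt\varepsilon$ for small $\varepsilon$.

At $p=(0,0,1/L)$ we have $G=\bar G$ and $\Gamma=h-i/L$. The derivation of (3.11) then applies directly by Assumption (A), and gives $\|G\|_*\lesssim1$. $\square$

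We next construct the drift of the flow. It is chosen so that the averaged resolvent keeps its Dirac point as the disorder strength varies.

**Proposition 3.5** (Critical curve). *For every $\lambda\in[0,\varepsilon/\sqrt{\log L}]$ there is exactly one Hermitian matrix $A=\Sigma_L(\lambda)$ such that $p=(\lambda,A,1/L)$ is stable and $\operatorname{Re}\Gamma(0)=0$. The function $\Sigma_L$ is continuous. At these points*
$$\Sigma_L(\lambda)=\operatorname{Re}\Xi_p(0)=O(\lambda),\qquad|\widehat G(k)|\lesssim1/\omega(k).\tag{3.12}$$

*Proof.* Let $Z$ be the set of pairs $(\lambda,A)$ with the two stated properties. It is compact, because the stable points form a compact set on which $\Gamma(0)$ is continuous.

On $Z$ we have $A=\operatorname{Re}\Xi_p(0)=O(\lambda)$. Proposition 3.3 then gives
$$\Gamma(k)=h(k)-i/L+O(\varepsilon\omega(k)).$$
Since $|(h(k)-i/L)^{-1}|\lesssim1/\omega(k)$, the bounds (3.12) hold on $Z$.

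By Proposition 3.4, $\Theta\ge2\sqrt\varepsilon$ on $Z$. Thus all pairs near $Z$ with $\lambda$ in the given interval are stable. The map $(\lambda,A)\mapsto\operatorname{Re}\Gamma(0)$ is smooth near $Z$, and by (3.9) its derivative in $A$ is $\mathrm{Id}+O(\varepsilon)$ on the Hermitian matrices. By the implicit function theorem, the projection $Z\to[0,\varepsilon/\sqrt{\log L}]$ is a local homeomorphism. Since $Z$ is compact, it is a covering map.

At $\lambda=0$ we have $\operatorname{Re}\Gamma(0)=A$. By the last claim of Proposition 3.4, the fibre over $0$ is therefore the single point $A=0$. Hence $Z$ is the graph of a continuous function. $\square$

*Proof of Theorem 2.4 and Corollary 2.5.* Fix $\lambda$ and put $\Sigma=\Sigma_L(\lambda)$. We join $p_0=(\lambda,\Sigma,1/L)$ to $(\lambda,\Sigma+B-\tau,\eta)$ by a path of points $p=(\lambda,\Sigma+B',\eta')$ in $\mathbb D$. First $B'$ moves linearly from $0$ to $B$, then from $B$ to $B-\tau$, and finally $\eta'$ decreases from $1/L$ to $\eta$.

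By Definition 2.3, the singular values of the Hermitian matrix $h(k)+B'$ are $\gtrsim|B'|$ along the path. By Assumption (A) they are also at least $c|k|-|B'|$. Since $|B'|+\eta'\gtrsim1/L$ throughout,
$$|(h(k)+B'-i\eta')^{-1}|\lesssim\frac1{\omega(k)+|B'|}.\tag{3.13}$$
If a point $p$ of the path is stable, we compare $\Xi_p(k)$ with $\Xi_{p_0}(0)=\Sigma+O(\varepsilon/L)$ by means of (3.9). This gives
$$\Gamma(k)=h(k)+B'-i\eta'+O\big(\varepsilon(\omega(k)+|B'|)\big).\tag{3.14}$$
By (3.13) and (3.14), Proposition 3.4 applies with $C_0$ depending only on the model parameters. Thus $\Theta$ takes no value in $[\sqrt\varepsilon,2\sqrt\varepsilon)$ along the path. As $p_0$ is stable, so is the whole path.

At the endpoint, (3.13) and (3.14) give
$$\widehat G(k)=(h(k)+B-z)^{-1}+O\Big(\frac{\varepsilon}{|k|+|B|}\Big).$$
Together with $\mathring G\mathbf e_k=\Phi_k\widehat G(k)$ and (3.5), this proves (2.5).

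For the corollary take $\eta=L^{-20}$. Summing (2.5) and the square of (3.13) over $k$ gives $\mathbb E\|(H^{\mathbb T}-z)^{-1}\|_{\rm hs}^2\lesssim L^4$. An eigenvalue within distance $\eta$ of $\tau$ contributes at least $1/(2\eta^2)$ to this squared norm, so it occurs with probability $O(\eta^2L^4)$. A union bound over $O(1/\eta)$ values of $\tau$ completes the proof. $\square$

## 4. Analysis of the self-energy

We now show that the critical curve is given to leading order by the Dyson equation.

**Proposition 4.1** (Born approximation). *If $L^{-1/3}\le\lambda\le\varepsilon/\sqrt{\log L}$, then*
$$\Sigma_L(\lambda)=\lambda^2\mathcal S[\langle h^{-1}\rangle]+O(\lambda^3).$$

*Proof.* We work at $p=(\lambda,\Sigma_L(\lambda),1/L)$ and set $g:=\bar G_{00}$. By (3.2) and (3.10),
$$|g|\lesssim1,\qquad\mathbb E|G_{00}-g|^2\lesssim\lambda^2\sum_y\mathbb E|G_{0y}|^2|G_{y0}|^2\le\lambda^2T(0)\lesssim\lambda^2.\tag{4.1}$$
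Fix $k$ and let $\phi:=\sum_yG_{0y}e^{ik\cdot y}\Gamma(k)$. By translation invariance, (3.5) and (3.8),
$$\mathbb E\phi=1,\qquad\mathbb E|\phi|^2\lesssim1,\qquad\Xi_p(k)=-\lambda\sum_a\Pi_a\,\mathbb E[v_{0,a}\phi].$$

Fix $a$ and write $v=v_{0,a}$. In this proof a prime indicates that $v$ has been replaced by an independent copy $v'$. The resolvent identity gives $\phi-\phi'=-\lambda(v-v')G'_{00}\Pi_a\phi$. Since $\phi'$ is independent of $v$, every bounded $f$ with $\mathbb Ef(v)=0$ satisfies
$$\mathbb E[f(v)\phi]=-\lambda\,\mathbb E\big[f(v)(v-v')G'_{00}\Pi_a\phi\big].$$
The choice $f(v)=v^2-1$ shows that $\mathbb E[v^2\phi]=1+O(\lambda)$. For $f(v)=v$ we replace $G'_{00}$ by $g$, using (4.1), and find
$$\mathbb E[v\phi]=-\lambda g\Pi_a\,\mathbb E[v^2\phi]+O(\lambda^2)=-\lambda g\Pi_a+O(\lambda^2).$$
Hence, uniformly in $k$,
$$\Xi_p(k)=\lambda^2\mathcal S[g]+O(\lambda^3).\tag{4.2}$$

It remains to evaluate $g=L^{-2}\sum_k\widehat G(k)$. By (4.2) and (3.12), $\Gamma(k)-h(k)=O(\lambda^2)$. Thus $|\widehat G(k)-h(k)^{-1}|\lesssim\lambda^2|k|^{-2}$ for $k\ne0$. We use this for $|k|\ge\lambda$, and we use (3.12) and Assumption (A) for $|k|<\lambda$. This gives
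$$g=L^{-2}\sum_{k\ne0}h(k)^{-1}+O(\lambda).$$
Since $|\nabla h(k)^{-1}|\lesssim|k|^{-2}$, the Riemann sum differs from $\langle h^{-1}\rangle$ by $O(L^{-1}\log L)=O(\lambda)$. The claim follows from (4.2) and (3.12). $\square$

## 5. Chern number rigidity

From now on $\varepsilon$ is fixed so that the results of Section 3 hold. The next proposition says that the mobility gap stays open along the flow.

**Proposition 5.1** (Localisation along the flow). *Let $L$ be large and odd, and let $B$ be $\kappa$-gapping with $|B|\ge L^{-1/2}$. For $0\le\lambda\le\varepsilon/\sqrt{\log L}$ let $H=h+\Sigma_L(\lambda)+B+\lambda V$ act on $\ell^2(\mathbb Z^2;\mathbb C^2)$. Then*
$$\mathbb E|(H-z)^{-1}_{xy}|^s\lesssim L\,2^{-|x-y|/L}$$
*for all $x,y$ and all $z\notin\mathbb R$ with $|\operatorname{Re}z|\le\kappa|B|/4$.*

We also need the homotopy invariance of the Chern number in a mobility gap, which goes back to [BES, RS]. The appendix contains a proof of the following version.

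**Lemma 5.2.** *Let $(A_t,\lambda_t)$ depend continuously on $t$ in an interval. If $H_t=h+A_t+\lambda_tV$ satisfies (2.3) at $\tau=0$ with locally uniform constants, then $\operatorname{Ch}(H_t)$ is constant.*

We first deduce the rigidity statements and then return to Proposition 5.1.

*Proof of Theorem 2.6.* Let $L$ be the largest odd integer not exceeding $e^{\varepsilon^2/\lambda^2}$. Set $\Sigma_\lambda:=\Sigma_L(\lambda)$ and $c:=\varepsilon^2/3$. For small $\lambda$, Proposition 4.1 gives (2.6), and $|B|\ge e^{-c/\lambda^2}$ implies $|B|\ge L^{-1/2}$.

Keeping $L$ fixed, consider the flow
$$H_t:=h+B+\Sigma_L\big(\sqrt{1-t}\,\lambda\big)+\sqrt{1-t}\,\lambda V,\qquad t\in[0,1].$$
It joins $H_0=H$ to $H_1=h+B$. By Proposition 5.1 every $H_t$ is an insulator, with constants independent of $t$. Lemma 5.2 gives $\operatorname{Ch}(H_0)=\operatorname{Ch}(H_1)$. $\square$

*Proof of Corollary 2.7.* Take $\Sigma_\lambda$ from Theorem 2.6 with $\kappa/4$ in place of $\kappa$, and put $B:=A-\Sigma_\lambda$. As in (3.13), $|M(k)|\lesssim(|k|+|B_0|)^{-1}$. The resolvent identity then yields $|\langle M\rangle-\langle h^{-1}\rangle|\lesssim|B_0|\log(1/|B_0|)$. By (2.2) and (2.6),
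$$|B-B_0|\lesssim\lambda^3+\lambda^2|B_0|\log(1/|B_0|).$$
For large $C$ and small $\lambda$ this gives $|B-B_0|\le\kappa|B_0|/2$. Then $B$ is $\kappa/4$-gapping, $|B|\ge e^{-c/\lambda^2}$, and the segment from $h+B$ to $h+B_0$ is gapped. Hence $H$ is an insulator with $\operatorname{Ch}(H)=\operatorname{Ch}(h+B_0)$. Finally, $h+B_0$ and $M$ have the same negative spectral projection. $\square$

For Proposition 5.1 we adapt the finite-volume method of [ASFH, AENSS]. We start from a torus, because a box with boundary carries edge states. Let $\mathbb E_X$ denote the expectation over the potential on a set $X$ only. The following lemma is proved in the appendix.

**Lemma 5.3.** *Let $G$ be the resolvent at $z\notin\mathbb R$ of (2.1), with $\lambda>0$, on a subset of $\mathbb Z^2$ or on a torus. For all sites $x,y,u,u'$,*
$$\mathbb E_{\{x,y\}}|G_{xy}|^{4s}\lesssim\lambda^{-4s},\qquad\big(\mathbb E_{\{x,y\}}|G_{uu'}|^{2s}\big)^{1/2}\lesssim\mathbb E_{\{x,y\}}|G_{uu'}|^s.\tag{5.1}$$

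*Proof of Proposition 5.1.* Write $G=(H-z)^{-1}$. We use the Combes–Thomas estimate [AW], on $\mathbb Z^2$ and on the torus. It states that if $z$ has distance at least $\delta\in(0,1]$ from the spectrum, then the resolvent kernel is $O(\delta^{-1}e^{-c\delta|x-y|})$.

If $\lambda\le1/L$, then $\|H-h-B\|\lesssim1/L$. So $z$ has distance at least $\kappa|B|/4$ from the spectrum, and the claim follows. We may therefore assume $\lambda\ge1/L$.

Let $Q$ be the box of $L\times L$ sites centred at $x$. Let $G^{\mathbb T}$ be the resolvent on $Q$ with periodic boundary conditions, and let $G^{\rm out}$ be the resolvent of the restriction of $H$ to $Q^c$. For $u\in Q$ with $|u-x|\ge L/5$ we claim
$$\big(\mathbb E|G^{\mathbb T}_{xu}|^{2s}\big)^{1/2}\lesssim L^{-4+s}.\tag{5.2}$$
Outside the event in Corollary 2.5, the Combes–Thomas estimate gives $|G^{\mathbb T}_{xu}|\lesssim Le^{-c\sqrt L}$. By Cauchy–Schwarz and (5.1), the event itself contributes $O(L^{-8}\lambda^{-2s})$ to the expectation. This proves (5.2).

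Let $\chi$ be the indicator of $\{u:|u-x|\le L/4\}$. Then $G^{\mathbb T}\chi-\chi G=G^{\mathbb T}[\chi,h]G$. The commutator has $O(L)$ non-zero blocks, all within bounded distance of $\{|u-x|=L/4\}$. Let $b\in Q$ satisfy $\chi(b)=0$. Cauchy–Schwarz, (5.1) and (5.2) give
$$\mathbb E_Q|G_{xb}|^s\lesssim L\cdot L^{-4+s}\cdot L^s,\tag{5.3}$$
uniformly in the potential outside $Q$.

For $y\notin Q$ and $b'\notin Q$ we have the resolvent identities
$$G_{xy}=-\sum_{b\in Q,\,b'\notin Q}G_{xb}h_{bb'}G^{\rm out}_{b'y},\qquad G^{\rm out}_{b'y}=G_{b'y}+\sum_{u'\notin Q,\,u\in Q}G^{\rm out}_{b'u'}h_{u'u}G_{uy}.$$
Each sum has $O(L)$ non-zero terms. As $G^{\rm out}$ does not depend on the potential in $Q$, the first identity and (5.3) give
$$\mathbb E|G_{xy}|^s\lesssim L^{-2+2s}\max_{b'\notin Q,\ |b'-x|\le L}\mathbb E|G^{\rm out}_{b'y}|^s.$$
In the second identity we use Cauchy–Schwarz and both parts of (5.1):
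$$\mathbb E_{\{b',u'\}}\big[|G^{\rm out}_{b'u'}|^s|G_{uy}|^s\big]\lesssim L^s\,\mathbb E_{\{b',u'\}}|G_{uy}|^s.$$
Altogether, for $|x-y|\ge L$,
$$\mathbb E|G_{xy}|^s\le CL^{-1+3s}\max_{|u-x|\le L}\mathbb E|G_{uy}|^s.$$
The prefactor is at most $1/2$ for large $L$. We iterate this inequality $\lfloor|x-y|/L\rfloor$ times and finish with the first bound in (5.1). $\square$

## 6. Proof of the disorder-induced transition

*Proof of Theorem 2.8.* For (2.7) we have
$$-\det h(k)=\alpha^2(\sin^2k_1+\sin^2k_2)+(\beta^2-\gamma^2)w(k)^2\gtrsim|k|^2,$$
so Assumption (A) holds. The terms of $h^{-1}$ that are odd in $k$ integrate to zero. Therefore
$$\mathcal S[\langle h^{-1}\rangle]=\langle h^{-1}\rangle=J(\beta\sigma_3-\gamma).$$

The unitary $\psi(x)\mapsto\sigma_3\psi(-x)$ preserves $h$, the law of $V$ and the norm $\|\cdot\|_*$. It conjugates $A$ and $\Gamma(0)$ by $\sigma_3$. By the uniqueness in Proposition 3.5, $\Sigma_\lambda$ commutes with $\sigma_3$. We may thus write $\Sigma_\lambda=m_\lambda\sigma_3-E_\lambda$, and (2.6) gives the asymptotics of $m_\lambda$ and $E_\lambda$. Now $H=h+\Sigma_\lambda+B+\lambda V$ with
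$$B=\mu\sigma_3-e,\qquad\mu=m-m_\lambda,\qquad e=E_F-E_\lambda.$$

We claim that $B$ is $\kappa$-gapping with $\kappa=(1-\vartheta)/4$ whenever $|e|\le\vartheta|\mu|$ and $\mu\ne0$ is small. These conditions are preserved under $B\mapsto\theta B$, so it suffices to consider $\theta=1$. If $|k|\ge C_1|\mu|$ with $C_1$ large, Assumption (A) shows that the singular values of $h(k)+B$ are at least $|\mu|$. If $|k|\le C_1|\mu|$, then $w(k)=O(\mu^2)$ and the eigenvalues are
$$-e\pm\sqrt{\alpha^2(\sin^2k_1+\sin^2k_2)+\mu^2}+O(\mu^2).$$
Their moduli are at least $(1-\vartheta)|\mu|/2$. Since $|B|\le2|\mu|$, the claim follows.

The invertible matrix $h(k)+B$ has one negative eigenvalue at $k=0$, and hence at every $k$. So $\operatorname{Ch}(h+B)$ is, up to sign, the degree of $d/|d|$, where $d(k)=(\alpha\sin k_1,-\alpha\sin k_2,\mu+\beta w(k))$. The south pole has no preimage if $\mu>0$. It has the single regular preimage $k=0$ if $-4\beta<\mu<0$. Part (1) now follows from Theorem 2.6, and we have also proved the statement about $\lambda=0$ in part (2).

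For the rest of part (2), set $\mu_0=m-\beta J\lambda^2$. Then $\mu=\mu_0+O(\lambda^3)$ and $e=(\gamma/\beta)\mu_0+O(\lambda^3)$. Since $\vartheta>|\gamma|/\beta$, part (1) applies once $|\mu_0|\ge C\lambda^3$, and $\mu$ has the sign of $\mu_0$.

Finally, for $E_F=E_\lambda$ the Chern numbers at $m=m_\lambda\pm e^{-c/\lambda^2}$ differ. Part (3) therefore follows from Lemma 5.2. $\square$

## Appendix A. Auxiliary results

*Proof of Lemma 3.1.* Normalise $\|K\|_*=1$. Covering a ball of radius $R$ by balls of radius $\lceil\rho\rceil$ gives, for real $R,\rho\ge0$,
$$\sum_{y:|y-u|\le R}\ \sum_{x:|x-y|\ge\rho}\widetilde K_{xy}^4\lesssim\Big(1+\frac R{1+\rho}\Big)^2.\tag{A.1}$$

*Step 1: a Sobolev inequality.* We show that
$$\|\widetilde Kf\|_4\lesssim\|f\|_{4/3}.\tag{A.2}$$
The argument splits the mass of an extremiser, in the spirit of [Li, CK]. Let $N$ be the maximum of $\sum_{x,y}\widetilde K_{xy}\nu_x^{3/4}\nu_y^{3/4}$ over probability vectors $\nu$. For unit vectors $f,g\in\ell^{4/3}$, the choice $\nu=(|f|^{4/3}+|g|^{4/3})/2$ shows that $|\langle g,\widetilde Kf\rangle|\le2^{3/2}N$. It therefore suffices to prove $N\lesssim1$.

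Fix a maximiser $\nu$, and let $\mathcal Q(X,Y)$ be the above sum restricted to $X\times Y$. Then
$$\mathcal Q(X,X)\le N\nu(X)^{3/2},\qquad\mathcal Q(X,\mathbb T)\le2^{3/2}N\nu(X)^{3/4},\qquad\mathcal Q(X,Y)\le\Big(\sum_{X\times Y}\widetilde K_{xy}^4\Big)^{1/4}.\tag{A.3}$$
The first two bounds follow by homogeneity and the third by Hölder's inequality.

Let $r\ge0$ be the least integer such that some ball $\{|x-u|\le r\}$ has mass at least $1/100$. If $r=0$, we split off the point $u$ and obtain $N\le0.99^{3/2}N+2$.

If $r\ge1$, the ball $\{|x-u|\le2r\}$ is covered by $25$ balls of radius $r-1$, so its mass is at most $1/4$. For a positive integer $n$, one of the shells
$$Y=\{r+jr/n<|x-u|\le r+(j+1)r/n\},\qquad0\le j<n,$$
has mass at most $1/n$. Let $I$ and $O$ be the sets inside and outside this shell. Both have mass at most $0.99$, so $\nu(I)^{3/2}+\nu(O)^{3/2}\le0.99^{1/2}$. Their distance is at least $r/n$. By (A.1) and (A.3),
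$$N\le\mathcal Q(I,I)+\mathcal Q(O,O)+2\mathcal Q(Y,\mathbb T)+2\mathcal Q(I,O)\le\big(0.99^{1/2}+2^{5/2}n^{-3/4}\big)N+Cn^{1/2}.$$
Taking $n$ to be a large absolute constant gives $N\lesssim1$.

*Step 2: the first bound in (3.1).* Assume $\sum_b|W_b|^2=1$. By (A.2) and Hölder's inequality, the kernel $D_{xb}:=\widetilde K_{xb}|W_b|$ has norm $O(1)$ on $\ell^4$. Both $|(KWK)_{xy}|$ and $|(KWK)_{yx}|$ are at most $\sum_b\widetilde K_{xb}|W_b|\widetilde K_{by}$.

Fix $u,r$, and let $|y-u|\le r\le|x-y|$. We split the sum according to whether $|b-y|\ge r/2$. This bounds it by $(Df_y)(x)+(Dg_x)(y)$, where
$$f_y(b)=\widetilde K_{by}\mathbf 1(|b-y|\ge r/2),\qquad g_x(b)=\widetilde K_{xb}\mathbf 1(|b-u|\le2r,\ |x-b|\ge r/2).$$
Consequently, by (A.1),
$$\|KWK\|_{u,r}^4\lesssim\sum_{|y-u|\le r}\|f_y\|_4^4+\sum_x\|g_x\|_4^4\lesssim1.$$

*Step 3: the second bound in (3.1).* Split the matrix $(\widetilde K_{xy}^2)$ into its diagonal and $O(\log L)$ pieces supported on $r\le|x-y|<2r$, with $r$ dyadic. The diagonal has norm at most one. For the piece at scale $r$, partition $\mathbb T$ into rectangles with sides between $r$ and $2r$. Each resulting block has Hilbert–Schmidt norm $O(1)$ by (A.1), and each block row and column has $O(1)$ non-zero blocks. Thus every piece has norm $O(1)$. $\square$

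*Proof of Lemma 5.2.* Let $G(i\eta)=(H_t-i\eta)^{-1}$. As $\eta\downarrow0$, the operator $-i\eta G(i\eta)$ converges strongly to the projection onto $\ker H_t$. By (2.3) and Fatou's lemma this kernel is almost surely trivial. Hence, as a strong integral,
$$P=\frac12-\frac1{2\pi}\int_{\mathbb R}\operatorname{Re}G(i\eta)\,d\eta.$$
For $x\ne y$ we have $|G_{xy}(i\eta)|\le C\min\{|\eta|^{-1},\eta^{-2}\}$. The $(1-s)$-th power of this bound is integrable. Together with (2.3) this gives $\mathbb E|P_{xy}|\le Ce^{-c|x-y|}$, locally uniformly in $t$. So the series (2.4) converges locally uniformly.

Let $t_n\to t$. Then $H_{t_n}\to H_t$ in norm, and almost surely $0$ is not an eigenvalue of $H_t$. The Fermi projections therefore converge strongly, almost surely. By dominated convergence each term of (2.4) is continuous in $t$. Being continuous and integer valued, $\operatorname{Ch}(H_t)$ is constant. $\square$

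*Proof of Lemma 5.3.* Let $X=\{x,y\}$, and let $v_1,\dots,v_n$, with $n\le4$, be the random variables on $X$. By the Schur complement formula, the compression of $G$ to $X$ is $(\lambda V_X+Y)^{-1}$. Here $Y$ has size at most $4$, is independent of $V_X$, and has a definite imaginary part.

Substitute $v_1=t$ and $v_j=t+t_j$ for $j\ge2$. Since $\sum_a\Pi_a=1$, the compression becomes $(\lambda t+Y')^{-1}$, where $Y'$ does not depend on $t$ and $\operatorname{Im}Y'=\operatorname{Im}Y$. Choose an orthonormal basis in which $Y'=(y_{ij})$ is upper triangular, and put $d_j=|\lambda t+y_{jj}|$. Definiteness gives, for $i<j$,
$$|y_{ij}|^2\le4|\operatorname{Im}y_{ii}||\operatorname{Im}y_{jj}|\le4d_id_j.$$
So the triangular matrix with entries $(\lambda t+Y')_{ij}/\sqrt{d_id_j}$ has unimodular diagonal and bounded entries. Its inverse is bounded, whence $\|(\lambda t+Y')^{-1}\|\lesssim\max_jd_j^{-1}$. The joint density of $(t,t_2,\dots,t_n)$ is bounded with bounded support, and $4s<1$. Integrating first over $t$ gives the first bound in (5.1).

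For the second bound, the resolvent formula for finite-rank perturbations shows that each scalar entry of $G$ is a quotient $p_1/p_2$ of polynomials of degree at most $4$ in $v_1,\dots,v_n$. Let $[p]$ denote the largest modulus of a coefficient of $p$. We claim that every non-zero polynomial of this degree satisfies
$$|p|\lesssim[p]\quad\text{almost surely},\qquad\mathbb E_X|p|^{-1/8}\lesssim[p]^{-1/8}.\tag{A.4}$$
The first bound is immediate. In one variable, write $p=a\prod_j(v-\zeta_j)$. The second bound then follows from $[p]\le|a|\prod_j(1+|\zeta_j|)$, Hölder's inequality and
$$\sup_{\zeta\in\mathbb C}\mathbb E\Big(\frac{1+|\zeta|}{|v-\zeta|}\Big)^{1/2}\lesssim1.$$
In several variables, expand $p$ in powers of $v_1$ and choose a coefficient $q(v_2,\dots,v_n)$ with $[q]=[p]$. The integral over $v_1$ is $O(|q|^{-1/8})$, and induction completes the proof of (A.4).

Since $2s=1/8$, (A.4) and Jensen's inequality give
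$$\mathbb E_X|p_1/p_2|^{2s}\lesssim([p_1]/[p_2])^{2s},\qquad\mathbb E_X|p_1/p_2|^s\gtrsim([p_1]/[p_2])^s.$$
Applying this to the four entries of $G_{uu'}$ proves the second bound in (5.1). $\square$
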